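# The Lévy transformation of Brownian motion: rate of mixing and central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $TB=\int\operatorname{sgn}(B)\,dB$. Malric proved that almost every orbit of $T$ is dense, and Ling recently proved that $T$ is exact. We prove that correlations of Lipschitz functionals decay at least as fast as $n^{-1/2+o(1)}$, and that ergodic sums of smooth cylinder functionals satisfy the functional central limit theorem. We also show that the largest gap between the zeros of the first $n$ iterates is $n^{-2+o(1)}$.

## 1. Results

The Lévy transformation $TB=\int_0^\cdot\operatorname{sgn}(B_s)\,dB_s=|B|-L$ preserves Wiener measure $\mathbb W$. Its ergodicity was a long-standing question, recorded in [RY]. The main earlier results are these.

- Dubins and Smorodinsky [DS] proved that a discrete analogue is Bernoulli.
- Malric proved that the zeros of the iterates are dense in time [M1], and that almost every orbit is dense in Wiener space [M2]. See also Brossard and Leuridan [BL1].
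- Prokaj [P1, P2] gave criteria for mixing and exactness in terms of $m_n=\min_{k<n}|(T^kB)_1|$. In particular, tightness of $nm_n$ would suffice.
- Ling [Li] proved in November 2026 that $T$ is exact, hence mixing and ergodic.

These theorems are qualitative. To my knowledge no rate of mixing was known, and no central limit theorem beyond the martingale case noted below. We prove the following.

**Theorem A (rate of mixing).** For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $F,G:C[0,1]\to\mathbb R$ Lipschitz in the uniform norm and all $n\ge1$,
$$|\operatorname{Cov}(F(B),G(T^nB))|\le C_\varepsilon\, n^{-1/2+\varepsilon}\operatorname{Lip}(F)\operatorname{Lip}(G).$$

**Theorem B (invariance principle).** Let $F(w)=g(w_{t_1},\dots,w_{t_d})$, where $g$ is smooth, and $g$ and all its derivatives have polynomial growth. Put $S_N=\sum_{k<N}(F(T^kB)-\mathbb EF)$. Then $\sigma^2=\lim \mathbb ES_N^2/N$ exists, and $\mathbb ES_N^4=O(N^2)$. The linearly interpolated process $(N^{-1/2}S_{Ns})_{s\le1}$ converges in law in $C[0,1]$ to $\sigma$ times a Brownian motion.

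**Theorem C (sharp density of zeros).** Let $\Delta_n$ be the length of the longest subinterval of $[0,1]$ on which none of $B,\dots,T^{n-1}B$ vanishes. Almost surely,
$$m_n=n^{-1+o(1)}\qquad\text{and}\qquad \Delta_n=n^{-2+o(1)}.$$

If $\mathbb E[F\mid TB]=0$, for example if $F$ is odd, the summands in Theorem B are reverse martingale differences and $\sigma^2=\mathbb EF^2$. So the quadratic form $\sigma^2$ vanishes at most on a proper subspace. The theorem is new already for $F=B_1^2$.

Theorem A makes Malric's orbit theorem quantitative. Suppose a ball of radius $\rho$ in $C[0,1]$ has Wiener measure $p$. By Chebyshev's inequality, the first $N$ iterates all miss the concentric ball of radius $2\rho$ with probability at most $C_\varepsilon(\rho p)^{-2}N^{-1/2+\varepsilon}$.

The proofs use none of the earlier results listed above, so they also give a new proof of mixing. I do not claim that the exponent $1/2$ is optimal. I also do not prove a rate for exactness, tightness of $nm_n$, or the Bernoulli property.

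**Method.** A function that is nearly $T$-invariant is nearly invariant under reflections of the path about height $0$. The conditional expectations we study are also insensitive to certain polynomially small changes of the path. Reflecting a long piece of path about a small height $a$ changes its local time by much more than $a$. This amplifies the small symmetries, in a bounded number of steps, into reflections about almost macroscopic heights (§4). These control the visits of the iterates near zero (§5). It follows that $T^nB$ is close to a finite-variation process (§6), and time reversal turns this into decorrelation (§§7–8).

Several ingredients come from elsewhere. Flipping excursions is Malric's basic tool. The sign products $h_k$ and reflection couplings appear in [P1], and the folding maps $x\mapsto|x|-L$ appear in [Li]. Generating many reflections from a few goes back to [CV, BL2]. The counting argument in §5 is a Feynman–Kac bound of the kind used in [KL], and §7 adapts the forward–backward method of Lyons and Zheng [LZ]. Standard facts about Brownian motion are in [RY].

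## 2. Notation

For a Borel path $w$, put
$$L_{[s,t]}(w)=\lim_{m\to\infty}\tfrac m2\operatorname{Leb}\{u\in[s,t]:|w_u|\le 1/m\},$$
with value $0$ if there is no finite limit. Put $L_t=L_{[0,t]}$ and $Tw=|w|-L(w)$. Thus $Tw$ depends only on $|w|$. For Brownian paths, $L_t(w)=-\min_{[0,t]}Tw$. We write $\tau_l$ for the inverse local time, and $R_\tau w=2w_{\cdot\wedge\tau}-w$ for the path reflected after time $\tau$.

Let $x_k=T^kB$, with local time $L^k$ and inverse local time $\tau^k_l$. Put $h_k(t)=\prod_{i<k}\operatorname{sgn}x_i(t)$, so that $dx_k=h_k\,dB$. The sequence $(x_k)$ is stationary and has Brownian scaling. We often use the following fact.

> **Rigidity.** On a time interval where $x_0,\dots,x_{k-1}$ do not vanish, each of $x_0,\dots,x_k$ has the increments of $B$, up to a constant sign.

Throughout, $n$ is large. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-K})$ for every $K$, uniformly in auxiliary parameters. Polynomially many such events hold simultaneously w.o.p. For instance, on a given interval of length $t$, a Brownian motion w.o.p. has oscillation between $\sqrt t/\log n$ and $\sqrt t\log n$, and local time at most $\sqrt t\log n$.

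We write $X\lesssim Y$ for $X\le(\log n)^CY$. We write $X\prec Y$ if, for every $\varepsilon>0$, w.o.p. $X\le n^\varepsilon Y$. Unmarked norms are $L^2$ norms.

## 3. Separation of zeros

Let $D_k(t)=\min_{j<k}|x_j(t)|$, with $D_0=\infty$, and let $p_k(r)=\mathbb P(D_k(\tau^k_1)\le r)$. By scaling, $\mathbb P(D_k(\tau^k_l)\le r)=p_k(r/l)$.

**Lemma 1.**

1. We have $p_k(r)\le Ck\,r^{1/20}$.
2. For each $K$, the law of $(x_0(1),\dots,x_n(1))$ is the sum of a measure with density at most $n^{C_Kn}$ and a measure of mass at most $n^{-K}$.

*Proof.* Fix $k$ and $q\le1/2$, and put $M=\lfloor q^{-22}/4\rfloor$. Call a time $t$ *free* if $x_k(t)=0$ and $D_k(t)\ge q^{24}$. Let $\sigma_1$ be the first free time, and $\sigma_{i+1}$ the first free time at or after $\sigma_i+q^{50}$. The *cells* are the intervals $[\sigma_i,\sigma_i+q^{50}]$ for $i\le M$.

Form $B'$ by replacing $B$ in each cell by an independent Brownian bridge with the same endpoints. Perform the replacements from the last cell to the first. Each one preserves the law, by the strong Markov property, so $B'$ is a Brownian motion.

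Let $E$ be the event that all $M$ cells end before time $q^2$, and that $B$ and $B'$ oscillate by less than $q^{24}$ in each cell. We claim that
$$\mathbb P(E^c)\le Cq+2p_k(q^{21}).\tag{1}$$
Outside an event of probability $Cq$, the oscillation bounds hold, each cell carries $L^k$-mass at most $q^{24}$, and $\tau^k_{q^2}\le q^2/2$. The $L^k$-mass of the non-free times in $[\tau^k_{q^2/2},\tau^k_{q^2}]$ has mean at most $\frac12q^2p_k(q^{21})$. So, outside a further event of probability $2p_k(q^{21})$, the free times before $\tau^k_{q^2}$ have mass at least $q^2/4$. They cannot then be covered by $M-1$ cells. This proves (1).

On $E$, rigidity gives $x'_j=x_j$ outside the cells for all $j\le k$. Hence
$$x'_{k+1}=x_{k+1}-U\quad\text{after time }q^2,$$
where $U$ is the total change of $L^k$ in the cells.

The local time at $0$ of a unit-time bridge from $0$ to $z$ has density $(|z|+l)e^{-l^2/2-|z|l}$ for $l>0$. This density is log-concave and at most $1+|z|$. Suppose $B$ satisfies its part of the conditions in $E$. Then, given $B$, the variable $U$ is a sum of $M$ independent log-concave variables, each of variance at least $cq^{52}$. Such a sum is log-concave, and a log-concave density is at most the inverse of its standard deviation. So $U$ has conditional density at most $Cq^{-15}$.

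Put $r=q^{20}$. Outside an event of probability $Cq$, the local time of $x'_{k+1}$ passes from $1/2$ to $1$ within the time interval $[q^2,q^{-2}]$. On $E$ it is there the local time of $x_{k+1}$ at height $U$. Integrate over $U$ and use the occupation formula:
$$\tfrac12p_{k+1}(r)\le\int_{1/2}^1p_{k+1}(r/l)\,dl\le Cq+\mathbb P(E^c)+Cq^{-15}\int_0^{q^{-2}}\mathbb P(D_{k+1}(t)\le r)\,dt.$$
The last integral is at most $C(k+1)r/q$. Therefore
$$p_{k+1}(q^{20})\le C(k+1)q+4p_k(q^{21}).$$
Since $p_0=0$, iteration gives $p_k(q^{20})\le Ck\sum_{i\ge0}4^iq^{(21/20)^i}\le C'kq$. This proves part 1.

For part 2, take $q=n^{-K-3}$. The construction shows that the conditional law of $x_{k+1}(1)$ given $x_0(1),\dots,x_k(1)$ dominates a kernel with density at most $Cq^{-15}$. The mean missing mass of this kernel is at most $\mathbb P(E^c)\le Cnq$. Multiply these kernels over $k<n$. ∎

## 4. Mirrors

Fix $t_*\in(0,1]$, $\varepsilon\in(0,10^{-3})$ and $K\ge4$. Call a sequence $\chi_0,\dots,\chi_n$ of $[0,1]$-valued random variables *admissible* if $\chi_k$ is a function of $(x_i(t):i<k,\ t\ge t_*)$. Define $f_k$ by $f_k(x_k)=\mathbb E[\chi_k\mid x_k]$, and put
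$$d_k=\|f_k-f_{k+1}\circ T\|,\qquad \eta_k^2=n^{-K}+\sum_{|i-k|\le J}d_i^2\qquad(J\le k<n-J).$$
Here $J$ is a sufficiently large constant depending on $\varepsilon$ and $K$. All estimates will be uniform over admissible sequences. Since $0\le f_k\le1$, restricting to an event that holds w.o.p. changes a squared norm by at most $\eta_k^2$.

If $y,y'$ are Brownian motions with $|y|=|y'|$, then $Ty=Ty'$. So
$$\|f_k(y)-f_k(y')\|\le2d_k.\tag{2}$$
We shall extend (2) to reflections about other heights.

**Definition.** A *family of mirrors at time $t$* is a finite family of real random variables, defined together with a Brownian motion $y$. We require that the increments of $y$ after $t$ be independent of the family and $y|_{[0,t]}$ jointly. The *cost* of a mirror $b$ for a function $f$ is the supremum of $\|f(z)-f(z')\|$ over all triples $(z,z',b)$ such that
$$(z,b)\overset{d}=(z',b)\overset{d}=(y,b),\qquad z=z'\text{ on }[0,t],\qquad |z-b|=|z'-b|.$$

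In particular, the cost bounds $\|f(y)-f(R_\tau y)\|$ for each stopping time $\tau\ge t$ with $y_\tau=b$. By (2), the mirror $0$ has cost at most $2d_k$ for $f_k$.

**Lemma 2.** Let $n^{-2}\le v\le n^{-\varepsilon}$. There is a family of $\lesssim1$ mirrors at time $v^{1/2}$, each of cost at most $C\eta_k$ for $f_k$. W.o.p. one of them is within $v^{4/3}$ of $v$, and one is within $v^{4/3}$ of $-v$.

*Proof.* In the proof, $v\le n^{-\varepsilon}$ may be as small as any fixed negative power of $n$. Put $t=v^{3/4}$, $t'=v^{1/2}$ and $l=v^{1/3}$.

**Step 1: a shift gives a mirror.** Let $y$ be Brownian, and let $\tilde y$ have law at most $2\mathbb W$. Suppose that $\tilde y=y-b$ on $[t',\infty)$, and that the increments after $t'$ are independent of $(y,\tilde y)|_{[0,t']}$. Then $b$ is a mirror at time $t'$, with
$$\operatorname{cost}(b)\le2\|f_k(y)-f_k(\tilde y)\|+3d_k.\tag{3}$$

To see this, take a triple $(z,z',b)$ as in the definition. Sample an initial path on $[0,t']$ from the law of $\tilde y|_{[0,t']}$ given $(y|_{[0,t']},b)$, evaluated at $(z|_{[0,t']},b)$. Continue it by $z-b$ to get $\tilde z$, and by $z'-b$ to get $\tilde z'$. Both $(z,\tilde z)$ and $(z',\tilde z')$ have the law of $(y,\tilde y)$. Also $|\tilde z|=|\tilde z'|$, so $\|f_k(\tilde z)-f_k(\tilde z')\|\le2\sqrt2\,d_k$. This gives (3).

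**Step 2: a mirror gives a larger shift for the next iterate.** Let $x$ be a Brownian motion with a mirror $a$ at time $t$. If $a\notin[\frac12v^{3/2},2v^{3/2}]$, the construction below leaves $x$ unchanged and sets $b=0$.

Otherwise, let $\theta_0$ be the first visit of $x$ to $a$ after $t\vee\tau_l$. Let $\theta_{i+1}$ be the first return to $a$ after the first visit to $\{0,2a\}$ following $\theta_i$. Let $X$ be the local time of $x$ at $2a$ minus its local time at $0$. Given $a$, the steps $X_{\theta_{i+1}}-X_{\theta_i}$ are independent and symmetric, and their moduli are exponential with mean $2a$.

Starting at $\theta_0$, form $\lceil\log^2n\rceil$ consecutive *trials* $[\alpha,\beta]$. Each trial ends at the first $\theta_i$ for which $|X_{\theta_i}-X_\alpha|\ge v$. W.o.p. all of the following hold:

- $\tau_l\ge t$;
- the total number of steps is $\lesssim(v/a)^2$;
- the modulus of each step, and the local time at $0$ between $\tau_l$ and $\theta_0$, are $\lesssim a$;
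- both signs of $X_\beta-X_\alpha$ occur.

Since $v^2/a\le2v^{1/2}$, it follows that w.o.p.
$$\text{all trials end before }\tau_{l+v^{7/16}},\text{ and for each sign some trial has }|X_\beta-X_\alpha\mp v|\le v^{4/3}.\tag{4}$$

Fix a trial. Let $x^*=2a-x$ on $[\alpha,\beta]$, and $x^*=x$ elsewhere. Then $(x^*,a)$ has the law of $(x,a)$. Put
$$e=\|f_{k-1}(x)-f_{k-1}(x^*)\|.$$
Thus $e$ is at most the cost of $a$ for $f_{k-1}$.

Let $y=Tx$. If $\beta\le t'$, put $\tilde y=Tx^*$ and $b=X_\beta-X_\alpha$. Otherwise put $\tilde y=y$ and $b=0$. In both cases $\tilde y=y-b$ after $t'$. By Step 1, $b$ is a mirror at time $t'$ with cost at most $2e+4d_{k-1}+3d_k$ for $f_k$.

Now do this for every trial and every member $a$ of a family, one of whose members w.o.p. lies in $[\frac12v^{3/2},2v^{3/2}]$. By (4), the resulting family approximates both $\pm v$ on the event
$$\{L_{t'}(x)\ge2l\}=\{\min\nolimits_{[0,t']}y\le-2l\},$$
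apart from an event of superpolynomially small probability.

Negating $y$ and all the mirrors gives a second family, which works on $\{\max_{[0,t']}y\ge2l\}$. By (2), its costs are larger by at most $4d_k$. Realize both families with the same $y$, conditionally independently given $y|_{[0,t']}$. W.o.p. $\max_{[0,t']}|y|\ge2l$, so their union works w.o.p.

**Step 3: the start of the induction.** We claim that there is a constant $C_0$ such that, if $v\le n^{-C_0}$, the deterministic choice $a=v^{3/2}$ gives $e^2\le n^{-K}$.

Take $x=x_{k-1}$. Let $B^*$ be $B$ with its increments negated on $[\alpha,\beta]$; it is a Brownian motion. Let $\Omega_0$ be the event
$$\beta<t_*,\qquad \sup_{[\tau_l,\beta]}|x|\le v^{3/8},\qquad D_{k-1}(\tau_l)>3v^{3/8}.$$
Excursions higher than $u$ in modulus occur at rate $1/u$ in local time. So (4) and Lemma 1 give
$$\mathbb P(\Omega_0^c)\le Cl+v^{1/16}+p_{k-1}(3v^{1/24})+O(n^{-K-1})\le\tfrac12n^{-K}$$
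when $C_0$ is large.

On $\Omega_0$, rigidity shows that the iterates of $B$ and of $B^*$ with index below $k-1$ do not vanish on $[\tau_l,\beta]$. They therefore agree outside $[\alpha,\beta]$, and $T^{k-1}B^*=x^*$. In particular $\chi_{k-1}(B^*)=\chi_{k-1}(B)$ on $\Omega_0$. Write $f=f_{k-1}$. As $x^*$ is a function of $x$,
$$\mathbb E[f(x)f(x^*)]=\mathbb E[\chi_{k-1}(B)f(x^*)],\qquad \|f\|^2=\mathbb E[\chi_{k-1}(B^*)f(T^{k-1}B^*)].$$
These two quantities differ by at most $\mathbb P(\Omega_0^c)$. Hence $e^2\le2\mathbb P(\Omega_0^c)\le n^{-K}$.

**Step 4: conclusion.** Step 2 derives the statement for $(v,k)$ from the statement for $(v^{3/2},k-1)$. A bounded number of such reductions reaches the range of Step 3. Each reduction doubles the cost, adds a bounded number of terms $d_i$, and multiplies the size of the family by $2\lceil\log^2n\rceil$. ∎

**Lemma 3.** Let $b$ be a mirror at time $t$ with cost at most $C\eta_k$ for $f_k$. Let $S$ be the first zero of $y$ after $t$. If $m\in\mathbb Z$ and $\tau\ge S$ is a stopping time with $y_\tau=mb$, then
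$$\|f_k(y)-f_k(R_\tau y)\|\le C'(1+|m|)\eta_k.$$

*Proof.* Define $e_m$ as we defined the cost, but require $z=z'$ on $[0,S]$ and $|z-mb|=|z'-mb|$. Then $e_0$ and $e_1$ are $O(\eta_k)$. Reflecting both paths at $S$ gives $e_{-m}\le e_m+2e_0$.

For $m\ge2$, the two paths agree until their first visit to $b$ after $S$. Reflecting both at that time gives $e_m\le e_{2-m}+2e_1$. Induction finishes the proof. ∎

## 5. The iterates at a fixed time

Let $s(w)=\operatorname{sgn}(w_{1+e^{-n}}-w_1)$. A reflection before time $1$ changes the sign of $s$. W.o.p. none of the first $n$ iterates vanishes on $[1,1+e^{-n}]$, and then
$$s(x_k)=s(B)\,h_k(1)\qquad(k<n).\tag{5}$$

Call $\phi$ a *test function* if it depends only on $w|_{[t_*,1]}$, is bounded by $1$, and is $1$-Lipschitz in the uniform norm. Let $\mu_k$ be the measure $f_k^2\,\mathbb W$.

**Proposition 4.** For every admissible sequence and $J\le k<n-J$, the following hold.

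**(a)** If $1/n\le r\le1$, then $\mu_k(|w_1|\le r)\le n^{5\varepsilon}(r\|f_k\|^2+\eta_k^2)$.

**(b)** If $1/n\le r\le n^{-\varepsilon}$ and $I=\pm[r/4,r/3]$, then $r\|f_k\|^2\le n^{5\varepsilon}(\mu_k(sw_1\in I)+\eta_k^2)$.

**(c)** If $\phi$ is a test function, then $|\mu_k(s\phi)|\le n^{-1/40}\|f_k\|^2+n^{1/2}\eta_k^2$.

*Proof.* We drop the index $k$ where possible. If $y'$ is Brownian and $E\subset\{y'\in A\}$, then
$$\mathbb E[f(y)^2;E]\le2\mu(A)+2\|f(y)-f(y')\|^2.\tag{6}$$
We apply (6) to reflections, and sum over the mirrors of a family.

**(a)** Suppose $R:=r^{3/4}\le n^{-\varepsilon}$. Take $v\in[R/8,R/4]$ and its family of mirrors. W.o.p. $|y|$ exceeds $R$ somewhere in $[1/2,1]$. So if $|y_1|\le r$, the path meets a mirror near $v$ or near $-v$ during $[1/2,1]$. Reflecting at the first such visit gives $\big||y'_1|-2v\big|\le3r$. By (6),
$$\mu(|w_1|\le r)\lesssim\mu\big(\big||w_1|-2v\big|\le3r\big)+\eta^2.$$
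Averaging over $v$ gives
$$\mu(|w_1|\le r)\lesssim (r/R)\,\mu(|w_1|\le R)+\eta^2.$$
After a bounded number of iterations the radius exceeds $n^{-4\varepsilon/3}$. At that point bound the measure by $\|f\|^2$.

**(b)** Put $\lambda=n^{-\varepsilon/5}$. W.o.p. $\tau_\lambda\ge n^{-\varepsilon/2}$, so all the mirrors can be used after $\tau_\lambda$. For $i\ge1$, let
$$\nu_i(I)=\mu(sw_1\in I,\ L_1\ge i\lambda).$$
Let $R\le n^{-\varepsilon}$, and let $I\subset[-R,R]$ be an interval of length at least $\max(R^{5/4},1/(12n))$. We claim that
$$\nu_{i+1}([-R,R])\lesssim\frac R{|I|}\big(\nu_i(I)+\eta^2\big).\tag{7}$$

Split $[-R,R]$ into $O(R/|I|)$ intervals of length at most $|I|/4$. Fix one of them, with centre $c'$, and a sign $\varsigma$. Consider the paths with $y_1$ in this interval and $s(y)=\varsigma$. Let $c$ be the centre of $I$. Use the mirrors near $(c'-\varsigma c)/2$, or the mirror $0$ if this number has modulus below $n^{-2}$.

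W.o.p. the path reaches both $\pm2R$ between $\tau_{i\lambda}$ and $\tau_{(i+1)\lambda}$. So on $\{L_1\ge(i+1)\lambda\}$ it meets the mirror after $\tau_{i\lambda}$ and before time $1$. Reflect at the first such visit. The new path has $s(y')y'_1\in I$ and $L_1(y')\ge i\lambda$. Now (6) gives (7).

Put $R_0=n^{-\varepsilon}$. Apply (7) along the radii $R_{j+1}=\max(r,R_j^{5/4})$ until they reach $r$, and then once more to the interval $I$ of the statement. For a bounded integer $i_0$, this yields
$$\nu_{i_0}([-R_0,R_0])\lesssim r^{-1}\big(\mu(sw_1\in I)+\eta^2\big).\tag{8}$$

Next use a mirror $b$ near $R_0/4$. W.o.p. $|y_1|\le\log n$. So there is an integer $m$, with $|m|\lesssim n^\varepsilon$, such that $mb$ lies between $0$ and $y_1$ and $|2mb-y_1|\le R_0$. If $L_1\ge i_0\lambda$, the path visits $mb$ between $\tau_{i_0\lambda}$ and $1$. Lemma 3 and (6), summed over $m$ and $b$, give
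$$\mu(L_1\ge i_0\lambda)\lesssim n^{3\varepsilon}\big(\nu_{i_0}([-R_0,R_0])+\eta^2\big).\tag{9}$$

Finally, $\{L_1\ge i_0\lambda\}=T^{-1}\Gamma$, where $\Gamma=\{z:\min_{[0,1]}z\le-i_0\lambda\}$. The event $\Gamma\cup(-\Gamma)$ holds w.o.p. By (2), applied to $f_{k+1}$,
$$\|f_{k+1}\|\le2\|f_{k+1}1_\Gamma\|+C\eta.$$
Hence $\|f_k\|^2\le C\mu(L_1\ge i_0\lambda)+C\eta^2$. Combine this with (8) and (9).

**(c)** Now let $\Gamma$ be the set of paths that leave $[-\lambda,\lambda]$ for the first time before time $1/2$, and do so at $-\lambda$. The sets $\Gamma$ and $-\Gamma$ are disjoint, and their union holds w.o.p. By (2), the integral over $-\Gamma$ reduces to one over $\Gamma$, with $\phi(-\,\cdot)$ in place of $\phi$. We may also replace $f_k\circ T$ by $f_{k-1}$. These two changes cost $O(\eta\|f_k\|+\eta^2)$. So it suffices to bound
$$\mathbb E[\Psi(y)f(y)^2],\qquad\text{where now } f=f_{k-1}\text{ and } \Psi=(s\phi1_\Gamma)\circ T.$$

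Put $v=n^{-1/10}$. Let $b$ be the first mirror for $f$ that is within $v^{4/3}$ of $v$, and put $b=v$ if there is none. Let $\tau$ be the first visit of $y$ to $b\mathbb Z$ after time $1-v$, and let $y'=R_\tau y$.

On $\{Ty\in\Gamma\}$ we have $\tau_\lambda\le1/2$. So w.o.p. the zero $S$ of Lemma 3 comes before $\tau$ on this event. Sum Lemma 3 over the mirrors and over $|m|\lesssim1/v$. This gives
$$\|(f(y)-f(y'))1_\Gamma(Ty)\|\le v^{-2}\eta.$$

W.o.p. $\tau<1$, and each of $y,y',Ty,Ty'$ oscillates by at most $v^{2/5}$ on $[1-v,1+e^{-n}]$. If in addition $|y_1|>v^{1/3}$, neither $y$ nor $y'$ vanishes there, and so $s(Ty')=-s(Ty)$. Hence w.o.p.
$$|\Psi(y)+\Psi(y')|\le v^{1/3}+2\cdot1\{|y_1|\le v^{1/3}\}.$$
Since $y'$ is Brownian,
$$2\mathbb E[\Psi(y)f(y)^2]=\mathbb E\big[(\Psi(y)+\Psi(y'))f(y)^2\big]+\mathbb E\big[\Psi(y')(f(y')^2-f(y)^2)\big].$$
By (a), the right side has modulus at most
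$$Cn^{5\varepsilon}\big(n^{-1/30}\|f\|^2+\eta^2\big)+2n^{1/5}\eta\|f\|.$$
To conclude, use $2n^{1/5}\eta\|f\|\le n^{-1/20}\|f\|^2+n^{9/20}\eta^2$ and $\|f\|\le\|f_k\|+\eta$. ∎

**Proposition 5.** For every $\varepsilon>0$, each of the following holds w.o.p., uniformly in $r$ and $\phi$.

**(U)** For $r\ge1/n$, we have $\#\{k<n:|x_k(1)|\le r\}\le n^{1+\varepsilon}r$.

**(H)** For $n^{-1+\varepsilon}\le r\le n^{-\varepsilon}$, the sequence $(h_k(1)x_k(1))_{k<n}$ visits both $[r/4,r/3]$ and $-[r/4,r/3]$.

**(S)** For a test function $\phi$, we have $\big|\sum_{k<n}h_k(1)\phi(x_k)\big|\le3n^{39/40}$.

*Proof.* Let $V$ be a function of $w|_{[t_*,\infty)}$ with $|V|\le1$, and let $A\ge1$. Suppose that for every $K$ there is a $J$ such that all admissible sequences satisfy
$$\mu_k(V+V^2/A)\le A\eta_k^2\qquad(J\le k<n-J).\tag{10}$$
We first show that then, w.o.p.,
$$\sum_{k<n}V(x_k)\le A\log^2n.\tag{11}$$

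Put $\theta=1/(4(2J+1)A)$ and fix $m\le n-J$. Let $V_k=V$ for $J\le k<m$, and $V_k=0$ otherwise. The sequence
$$\chi_0=n^{-K/4},\qquad \chi_{k+1}=\min\big(1,\ \chi_ke^{\theta V_k(x_k)}\big)$$
is admissible.

Let $g=e^{\theta V_k}f_k$. Since $\mathbb E[\chi_{k+1}\mid x_k]\le g(x_k)$, we have $\langle g,f_{k+1}\circ T\rangle\ge\|f_{k+1}\|^2$. Therefore $\|g-f_{k+1}\circ T\|^2\le\|g\|^2-\|f_{k+1}\|^2$. It follows that
$$\|f_{k+1}\|^2+\tfrac12d_k^2\le\|g\|^2+\|g-f_k\|^2\le\|f_k\|^2+2\theta\,\mu_k(V_k+4\theta V_k^2).$$
Sum over $k$ and use (10). The terms $d_k^2$ on the right are absorbed by those on the left, leaving
$$(\mathbb E\chi_m)^2\le\|f_n\|^2\le n^{-K/2}+n^{1-K}.$$

If $\theta\sum_{J\le k<m}V(x_k)$ first exceeds $\frac K4\log n$ at $m$, then $\chi_m=1$. The probability that this happens for some $m$ is thus at most $2n^{1-K/4}$. As $K$ is arbitrary, (11) follows.

We may assume $\varepsilon$ is small. Apply Proposition 4 with $\varepsilon/10$, and put $a=n^{\varepsilon/2}$. Condition (10) then holds in three cases:

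- $V=1\{|w_1|\le r\}-4ar$ and $A=2a$. (If $4ar>1$, then (U) is trivial.)
- $V=r/(3a)-1\{sw_1\in I\}$ and $A=2$.
- $V=\pm\frac12s\phi-n^{-1/40}$ and $A=n^{1/2}$.

In the first two cases, use $V^2/A\le|V|/2$. By (5) and (11), these cases give (U), (H) and (S) respectively. ∎

## 6. Folding, and proof of Theorem C

We have $x_{k+1}=|x_k|-L^k$. Define the *shadow* sequence by the same recursion, started from zero:
$$\bar x_0=0,\qquad \bar x_{k+1}=|\bar x_k|-L^k.$$
Each $\bar x_k$ is a Lipschitz function of $L^0,\dots,L^{k-1}$, so it is a continuous adapted process of finite variation. Also $\bar x_k(t)$ is a function of $x_0(t),\dots,x_k(t)$, because $L^i=|x_i|-x_{i+1}$.

At a fixed time, put $y_k=h_kx_k$ and $u_k=h_k(x_k-\bar x_k)$. The numbers $x_k$ and $\bar x_k$ have opposite signs exactly when $y_k$ is strictly between $0$ and $u_k$. So
$$u_{k+1}=\begin{cases}2y_k-u_k&\text{if $y_k$ is strictly between $0$ and $u_k$,}\\ u_k&\text{otherwise.}\end{cases}\tag{12}$$
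In particular $|u_k|$ is nonincreasing, and a change of sign lowers it by $2|y_k|$.

**Lemma 6.** Uniformly in $t>0$, we have $|x_n(t)-\bar x_n(t)|\prec\sqrt t/n$.

*Proof.* By scaling take $t=1$. Fix a small $\varepsilon$, let $r\in[n^{-1+8\varepsilon},n^{-\varepsilon}]$ be a power of $2$, and put $M=\lceil n^{3\varepsilon}/r\rceil$. By stationarity, (U) and (H) hold w.o.p. for all the blocks of indices used below.

In a block of $M$ indices, (U) shows that at most $n^\varepsilon$ have $|y_k|\le1/M$. So the block contains $\lceil n^\varepsilon/r\rceil$ consecutive indices with $|y_k|>1/M$. By (H), on this stretch $y_k$ visits both of the intervals $\pm[r/4,r/3]$. If $|u_k|\ge r$ throughout, then (12) forces $u_k$ to change sign on the stretch.

Thus in each block, $|u_k|$ either falls below $r$ or decreases by at least $2/M$. W.o.p. $|u_0|\le\log n$. It therefore takes at most $n^{9\varepsilon}$ steps to get below $n^{-\varepsilon}$. After that, it takes $O(n^{6\varepsilon}/r)$ steps to get from $2r$ to $r$. The total over all $r$ is less than $n$, so $|u_n|\le2n^{-1+8\varepsilon}$. ∎

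**Proof of Theorem C.** Put $r=n^{-1+\varepsilon}$. By (H), $m_n\le r$ w.o.p.

By (H) and scaling, w.o.p. at every time $t=i/n^2\in(0,1]$ the numbers $h_k(t)x_k(t)$, $k<n$, meet both $(0,r]$ and $[-r,0)$. By rigidity, some iterate then vanishes before $B$ has moved by $r$. W.o.p. this takes time $\lesssim r^2$, so $\Delta_n\lesssim r^2$. Borel–Cantelli gives both upper bounds.

For the lower bounds, a union bound gives $\mathbb P(m_n\le\delta)\le n\delta$. Considering the interval $[1-\delta,1]$ gives $\mathbb P(\Delta_n<\delta)\le Cn\sqrt\delta$. Apply Borel–Cantelli along powers of $2$, and use monotonicity in $n$. ∎

## 7. Time reversal, and proof of Theorem A

Put $t^\circ=n^{-10}$, and write $\|\cdot\|_{dt}$ for the norm of $L^2([t^\circ,1])$. Fix a finite deterministic partition of $[t^\circ,1]$ into intervals. A *state process* is a process
$$H_t=H(t,x_0(t),\dots,x_n(t)),$$
with $H$ deterministic and Borel, that is a continuous semimartingale on each interval of the partition. Let $[H,x_0]$ be the sum of the increments of $\langle H,x_0\rangle$ over these intervals.

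**Lemma 7.** Let $\mathcal A$ be a family of at most $\exp(n\log^2n)$ state processes. W.o.p., every $H\in\mathcal A$ with $\|H\|_{dt}\le n^{100}$ satisfies
$$|[H,x_0]|\lesssim\sqrt n\,\big(\|H\|_{dt}+n^{-10}\big).$$

*Proof.* Write $x=(x_0,\dots,x_n)$, and let $w$ denote the increments of $B$ on $[t^\circ,1]$. We have
$$x_{k+1}(t)-x_{k+1}(s)=|x_k(t)|-|x_k(s)|-L_{[s,t]}(x_k).\tag{13}$$

Read forwards, (13) defines for each $w$ a Borel map $x(t^\circ)\mapsto x(1)$. This map adds to each coordinate a function of the preceding coordinates, so it preserves Lebesgue measure. Now $x(t^\circ)$ is independent of $w$. By Lemma 1 and scaling, for each $K$,
$$\operatorname{Law}(x(1),w)\le n^{C_Kn}\,\operatorname{Leb}\otimes\operatorname{Law}(w)+\big(\text{a measure of mass at most }n^{-K}\big).\tag{14}$$
Read backwards, (13) expresses $x(t)$ as a Borel function of $x(1)$ and of the increments of $w$ on $[t,1]$.

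Refine the partition by points $s_i$, with $\delta_i=s_{i+1}-s_i$ and $\Delta_iB=B_{s_{i+1}}-B_{s_i}$. Put
$$\Sigma^+=\sum_i H_{s_{i+1}}\Delta_iB,\qquad Q^+=\sum_i H_{s_{i+1}}^2\delta_i,$$
using one-sided values at the original partition points. Define $\Sigma^-$ and $Q^-$ in the same way with $H_{s_i}$. As the mesh tends to zero, $\Sigma^+-\Sigma^-\to[H,x_0]$ and $Q^\pm\to\|H\|_{dt}^2$ in probability. Choose the mesh so that, with probability $1-e^{-n}$, all these errors are below $n^{-20}$ for all $H\in\mathcal A$.

For real $\theta$, the variable $\exp(\theta\Sigma^--\theta^2Q^-/2)$ has mean $1$. The same is true of $\exp(\theta\Sigma^+-\theta^2Q^+/2)$ when the terminal state is held fixed and $w$ is Brownian. Indeed, $H_{s_{i+1}}$ then depends only on increments later than $\Delta_iB$.

So each inequality
$$\theta\Sigma^\pm-\theta^2Q^\pm/2\le n\log^3n$$
fails with probability at most $e^{-n\log^3n}$ under the corresponding law. Apply (14) on the set $\{\max_k|x_k(1)|\le n\}$, and take a union bound. W.o.p. under the true law, these inequalities hold for all $H\in\mathcal A$ and all $\theta=\pm2^i$ with $|i|\le n$. Optimize over $\theta$. ∎

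We also need a consequence of Fubini's theorem. If an estimate holds w.o.p. at each time, uniformly in time, then w.o.p. it holds outside a set of times of measure $n^{-100}$. In the applications below, all integrands are w.o.p. bounded by $n^{20}$, so these exceptional times are negligible.

**Proof of Theorem A.** Apply Lemma 7 to $H=\psi(t)(x_n-\bar x_n)$. Here $\psi$ ranges over the $2^n$ sign functions that are constant on the intervals $[i/n,(i+1)/n)$. The shadow has finite variation, so $[H,x_0]=\int_{t^\circ}^1\psi h_n\,dt$. By Lemma 6, $\|H\|_{dt}\prec1/n$. Hence
$$\sum_{i<n}\Big|\int_{i/n}^{(i+1)/n}h_n(t)\,dt\Big|\prec n^{-1/2}.\tag{15}$$

By polygonal approximation and mollification, we may assume $F=g(w_{t_1},\dots,w_{t_d})$ with $g$ smooth and $\sum_i|\partial_ig|\le1$, and likewise for $G$. Then
$$F(B)=\mathbb EF+\int_0^1\phi_t\,dB_t,\qquad \phi_t=\mathbb E\Big[\sum_{t_i>t}\partial_ig\ \Big|\ \mathcal F_t\Big].$$
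So $|\phi|\le1$, and $\phi$ is a difference of two $[0,1]$-valued supermartingales.

Such a supermartingale $Y$ satisfies, along any partition,
$$\sum\mathbb E(\Delta Y)^2=\sum\mathbb E\big[\Delta(Y^2)-2Y\Delta Y\big]\le3.$$
Use the partition with points $i/n$ and $(i+u)/n$, and average over $u\in[0,1]$. This gives
$$\mathbb E\int_0^1|\phi_t-\phi_{\lfloor nt\rfloor/n}|^2\,dt\le C/n.$$
The same bounds hold for the integrand $\gamma$ of $G(x_n)$ with respect to $x_n$. Finally,
$$\operatorname{Cov}(F(B),G(x_n))=\mathbb E\int_0^1\phi_t\gamma_th_n(t)\,dt.$$
Freezing $\phi\gamma$ at the times $i/n$ costs $O(n^{-1/2})$, and (15) bounds what remains. ∎

In particular $T$ is mixing, so all its powers are ergodic.

## 8. Proof of Theorem B

By scaling, assume $0=t_0<t_1<\dots<t_d=1$. Assume also $\mathbb EF=0$, and take $t_*=t_1$. For $t\in[t_p,t_{p+1}]$,
$$\mathbb E[F(x_k)\mid\mathcal F_t]=U(t,x_k(t);\omega_k),\qquad \omega_k=(x_k(t_1),\dots,x_k(t_p)).$$
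Here $U=U_p$ is smooth, and its derivatives have polynomial growth. Put $\phi_k(t)=\partial_xU(t,x_k(t);\omega_k)$. For an interval $I$ of integers, put $Z_I=\sum_{k\in I}h_k\phi_k$. Then
$$\sum_{k\in I}F(x_k)=\int_0^1Z_I\,dB.$$
Let $Q_I=\int_0^1Z_I^2\,dt$ be the quadratic variation of this stochastic integral. Let $Z_I^*$ be the maximum of $|Z_{I'}|$ over the initial segments $I'$ of $I$.

**Lemma 8.** Let $n$ be a power of $2$, let $I=[0,n)$, and let $I'\subset[2n,4n)$ be an interval. Then
$$\Big|\int_0^1Z_IZ_{I'}\,dt\Big|\prec n^{1/2-1/160}\,W,\qquad\text{where } W=\|1+Z_{I'}^*\|_{dt}.$$

*Proof.* W.o.p. all the iterates involved are bounded by $\log n$ on $[0,1]$. The derivatives of $U$ that occur are then $\lesssim1$. The times before $t^\circ$ are negligible, and we treat each interval $[t_p\vee t^\circ,t_{p+1}]$ separately.

Round the parameters $\omega_k$ to a grid of mesh $n^{-10}$. This changes each $Z$ by $O(n^{-8})$, and leaves $e^{O(n\log n)}$ possible parameter arrays. We make the stochastic calculus computations below for each deterministic array, and apply Lemma 7 to all arrays at once. We then evaluate at the array that actually occurs.

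Split $I$ into groups $G=[j,j+m)$, where $m\asymp n^{1/4}$ is a power of $2$. Each group gives two state processes.

**The process $X_G$.** Start the shadow at index $j$, so that $\bar x_j=0$, and put
$$X_G=\sum_{k\in I'}\big(U(t,x_k;\omega_k)-U(t,\bar x_k;\omega_k)\big).$$
The shadows have finite variation, so $d\langle X_G,x_j\rangle=h_jZ_{I'}\,dt$.

Let $u_k=h_k(x_k-\bar x_k)$. By Lemma 6, $|u_k|\prec\sqrt t/n$ on $I'$. By (12) and (U), $u_k$ changes value $\prec1$ times on $I'$. By Taylor's formula, $X_G=\sum_{k\in I'}h_k\phi_ku_k$ up to an error $\prec1/n$. Summing over the stretches where $u_k$ is constant gives
$$|X_G|\prec(1+Z^*_{I'})/n.\tag{16}$$

**The process $A_G$.** Let $\varsigma:\mathbb R\to[-1,1]$ be smooth and equal to $\operatorname{sgn}$ outside $[-1,1]$. Put
$$A_G=\sum_{i\in G}\phi_i\prod_{j\le i'<i}\varsigma\big(nx_{i'}/\sqrt t\big),\qquad N_G=\#\{i\in G:|x_i|\le\sqrt t/n\}.$$
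Thus $A_G$ is a smoothed version of $h_jZ_G$, and
$$|A_G-h_jZ_G|\lesssim mN_G,\qquad \Big|\frac{d\langle A_G,x_j\rangle}{dt}\Big|\lesssim m\Big(1+\frac{nN_G}{\sqrt t}\Big).\tag{17}$$

By (U), $\sum_GN_G\prec1$. Next rescale time $t$ to $1$, and clip the arguments of $\partial_xU$ at $\pm\log n$. This makes $\phi_i(t)$ a multiple $\lesssim1$ of a test function of the rescaled path $x_i$. So (S) gives $|Z_G|\prec m^{39/40}$. Therefore
$$\sum_GA_G^2\prec nm^{19/20}.\tag{18}$$

**Combining the estimates.** The product rule gives
$$\int Z_GZ_{I'}\,dt=[A_GX_G,x_j]-\int X_G\,d\langle A_G,x_j\rangle+\int(h_jZ_G-A_G)\,h_jZ_{I'}\,dt.$$
Sum over $G$. By (16), (17) and $\int_{t^\circ}^1dt/t\lesssim1$, the last two terms contribute $\prec mW$.

For the first term, apply Lemma 7 to the iterates $x_j,\dots,x_{j+4n}$. By Cauchy–Schwarz, (16) and (18),
$$\sum_G|[A_GX_G,x_j]|\prec\sqrt n\cdot\sqrt{n/m}\cdot\big(nm^{19/20}\big)^{1/2}\cdot\frac Wn=\sqrt n\,m^{-1/40}\,W.$$
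Since $m\asymp n^{1/4}$, the lemma follows. ∎

**The quadratic variation grows linearly.** Let $v_n$ be the maximum of $\|Q_{[0,m)}\|/m$ over the powers of two $m\le n$. An initial segment of a dyadic interval $I'$ of length $n$ is a union of at most $1+\log_2n$ dyadic intervals. By Cauchy–Schwarz and stationarity,
$$\Big\|\int_0^1(Z^*_{I'})^2\,dt\Big\|\le(1+\log_2n)^2\,nv_n.$$

Let $I,I'$ be dyadic intervals of length $n$, with $I'$ to the right of $I$ and a gap of $n$ or $2n$ between them. Lemma 8 then gives
$$\Big\|\int_0^1Z_IZ_{I'}\,dt\Big\|\le Cn^{1-1/200}(1+\sqrt{v_n}).\tag{19}$$
The exceptional event is handled by Hölder's inequality, since the $\phi_k$ have bounded moments of every order. The same bound holds if $I'$ is replaced by an initial segment.

Fix a power of two $n_0$, and expand $Q_{[0,N)}$ as a sum over pairs of indices. Let $Q^{\rm near}$ collect the pairs that lie in equal or adjacent dyadic intervals of length $n_0$.

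For any other pair, take the largest $n\ge n_0$ at which its two dyadic intervals of length $n$ are neither equal nor adjacent. The gap between these intervals is $n$ or $2n$. This partitions the remaining pairs into products of the kind in (19), with $O(N/n)$ products for each $n$. Hence
$$\|Q_{[0,N)}-Q^{\rm near}\|\le CN\sum_{\substack{n_0\le n\le N\\ n\text{ dyadic}}}n^{-1/200}(1+\sqrt{v_n}).\tag{20}$$

For $n_0=1$ we have $\|Q^{\rm near}\|\le CN$. So $v_N\le C(1+\sqrt{v_N})$, and $v_N$ is bounded. Thus $\|Q_{[0,N)}\|\le CN$ for all $N$. The Burkholder–Davis–Gundy inequality gives $\mathbb ES_N^4\le CN^2$. With stationarity, this proves tightness in $C[0,1]$.

**Convergence.** By the ergodic theorem for $T^{n_0}$, the ratio $Q^{\rm near}/N$ converges in $L^2$ to a constant. By (20), it differs from $Q_{[0,N)}/N$ by $O(n_0^{-1/200})$ in $L^2$, uniformly in $N$. Letting $n_0\to\infty$, we find a constant $\sigma^2$ such that
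$$Q_{[0,N)}/N\to\sigma^2\quad\text{in }L^2.$$
Taking expectations gives $\mathbb ES_N^2/N\to\sigma^2$.

Finally, fix $0=s_0<s_1<\dots<s_q\le1$, and let $I_i=[\lfloor Ns_{i-1}\rfloor,\lfloor Ns_i\rfloor)$. By stationarity, the last limit applies to every union of consecutive $I_i$. Polarization then gives
$$\frac1N\int_0^1Z_{I_i}Z_{I_j}\,dt\to\sigma^2(s_i-s_{i-1})\,1_{\{i=j\}}\quad\text{in }L^2.$$
So every linear combination of the normalized block sums is the terminal value of a continuous martingale whose quadratic variation converges in probability to the required constant. By the Dambis–Dubins–Schwarz theorem, it converges in law to the corresponding centred Gaussian. This identifies the finite-dimensional limits and completes the proof. ∎

## References

[BL1] J. Brossard, C. Leuridan, Densité des orbites des trajectoires browniennes sous l'action de la transformation de Lévy, *Ann. Inst. H. Poincaré Probab. Statist.* 48 (2012), 477–517.

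[BL2] J. Brossard, C. Leuridan, Characterising Ocone local martingales with reflections, *Séminaire de Probabilités XLV* (2013).

[CV] L. Chaumont, L. Vostrikova, Reflection principle and Ocone martingales, *Stochastic Process. Appl.* 119 (2009).

[DS] L. Dubins, M. Smorodinsky, The modified, discrete, Lévy-transformation is Bernoulli, *Séminaire de Probabilités XXVI* (1992), 157–161.

[KL] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.

[Li] Z. Ling, The Brownian Lévy transformation is exact, arXiv:2611.34609 (2026).

[LZ] T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, *Astérisque* 157–158 (1988).

[M1] M. Malric, Densité des zéros des transformés de Lévy itérés d'un mouvement brownien, *C. R. Math.* 336 (2003), 499–504.

[M2] M. Malric, Density of paths of iterated Lévy transforms of Brownian motion, arXiv:math/0511154; *ESAIM Probab. Stat.* 16 (2012), 399–424.

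[P1] V. Prokaj, Some sufficient conditions for the ergodicity of the Lévy transformation, arXiv:1206.2485.

[P2] V. Prokaj, On the exactness of the Lévy-transformation, arXiv:1407.2974.

[RY] D. Revuz, M. Yor, *Continuous Martingales and Brownian Motion*, Springer, 1991.
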